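\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sig}{sig}

\title{Canonical bases for symplectic resolutions: reduction to rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

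\begin{abstract}
Hikita conjectured that the $K$-theoretic canonical bases of a conical symplectic resolution consist of summands of tilting bundles. For hyperk\"ahler resolutions we reduce this conjecture to the fixed loci of subtori of codimension one. This proves it at every generic slope when these loci are surfaces or points, in particular for all $T^*(G/P)$.
\end{abstract}

\maketitle

\section{Introduction}

Representations of a semisimple Lie algebra in large characteristic are governed by a tilting bundle on the Springer resolution. Bezrukavnikov--Mirkovi\'c \cite{BM} showed that its summands form Lusztig's canonical basis \cite{Lu}, which makes the irreducible characters computable. Hikita \cite{H1} recast Lusztig's definition in terms of stable bases \cite{Ok} and conjectured the same statement for conical symplectic resolutions with isolated fixed points, at every generic slope. This conjecture underlies the elliptic theory of \cite{H2}, where the canonical bases at all slopes serve as leading terms. It is also closely tied to the Koszulity conjecture for modular categories $\mathcal O$ \cite{Lo2} in the Bezrukavnikov--Okounkov program.

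Tilting bundles exist in general by Kaledin \cite{Ka}. The difficulty is to show that their endomorphism algebras are positively graded. Earlier results rely on a special model of the variety: the affine flag variety of the dual group \cite{BM,BL}, toric combinatorics \cite{H1,MW}, a Coulomb branch description \cite{We}, or explicit bundles on $T^*\mathrm{Gr}(2,N)$ \cite{Ts}.

We give an argument that uses no such model. Our main result, Theorem~\ref{main}, says that a hyperk\"ahler resolution satisfies the conjecture as soon as positivity holds for the fixed loci of subtori of codimension one. No assumption is needed on loci of dimension at most two. The conjecture therefore holds for every hyperk\"ahler resolution of GKM type, including the cotangent bundles of all partial flag varieties. We also obtain Koszulity, a Lusztig type character formula in large characteristic, and Hodge--Riemann relations for Shapovalov forms.

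The proof has three steps. First, we turn the resolution of a stable envelope into a self-dual matrix factorization of the moment map. Hyperk\"ahler rotation then relates signatures to the stable basis at $v=\sqrt{-1}$. Second, we read the equation of this factorization as a set of K\"ahler identities, which derive positivity from a weak Lefschetz bound on $\Ext$ groups. Third, we propagate this bound from rank one along a gallery of chambers.

The model for this strategy is the work of Elias--Williamson and Williamson on Soergel bimodules \cite{EW,Wi}, which follows de Cataldo--Migliorini. Our resolutions take the place of Rouquier complexes. The comparison of signatures with Hodge gradings goes back to \cite{ALTV,SV}. The construction of the tilting bundles follows \cite{BK,Ka,Lo2}, and the use of grade restriction windows to lift stable envelopes is an idea of Halpern-Leistner--Maulik--Okounkov.

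We do not prove the whole conjecture. The rank one case in dimension at least four is left open, and we do not construct elliptic lifts.

Section 2 contains the definitions and the main theorem. In section 3 we construct the tilting bundles and their duality. Section 4 carries out the first two steps, and section 5 the third.

\section{Canonical bases and tilting bundles}

\subsection{Setting}

Let $X$ be a conical symplectic resolution of dimension $2n$, projective over its affinization. Weights of the conical torus $\bS$ are called \emph{degrees}. Functions have nonnegative degree, and the symplectic form has degree $2$. Let $H$ be a Hamiltonian torus commuting with $\bS$, with $X^H$ finite. Its weights on the spaces $T_p^*X$ are called \emph{roots}.

Complexes are bounded, coherent and $H\times\bS$-equivariant. We write $\Hom$ and $\Ext$ for the $H$-invariant parts, graded by degree. The shift $\la1\ra$ raises degrees by one and acts on $K$-theory by $v$.

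Put $\ft=H^2(X,\C)=\mathrm{Pic}(X)\otimes\C$. After linearizing a basis of line bundles, let $\mu_p(\lambda)$ be the weight of $\lambda\in\ft$ at $p\in X^H$. We fix a real ample class $\eta$ and a slope $s\in\ft_{\mathbb R}$. We call $s$ \emph{generic} if, for all $p,q$ and all cocharacters $\zeta$, the function $\la\mu_p-\mu_q,\zeta\ra$ is either identically zero or irrational at $s$. Every alcove contains such slopes, and we assume that $s$ is one.

Let $\zeta$ be a cocharacter and $Y$ a component of $X^\zeta$. The conormal bundle of $Y$ splits as $N_Y^+\oplus N_Y^-$ by the sign of $\zeta$. Let $Z_Y$ be the Bia{\l}ynicki-Birula cell with conormal bundle $N^-_Y$ along $Y$, and let $Z^\zeta$ be the closed set $\bigcup_YZ_Y$. The \emph{$\zeta$-level} of a weight $\chi$ at $q\in Y^H$ is
\[
\la\chi-\mu_q(s)-\tfrac12\det N_Y^+,\zeta\ra .
\]
A complex has $\zeta$-level $\le c$ if this holds for all weights of its derived fibers at fixed points.

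Let $\Pi_q$ be the Newton polytope of $\bigwedge N_q^+$, centered at the origin. It does not depend on the chamber. The weight $\chi$ has $\zeta$-level $\le\la\gamma,\zeta\ra$ for every $\zeta$ if and only if $\chi\in\gamma+\mu_q(s)+\Pi_q$.

\subsection{Stable complexes}

Fix $\zeta$ and $c$, and let $Y$ be the union of the components of $X^\zeta$ on which $c$ is a possible level. If $F$ has $\zeta$-level $\le c$, let $\bar F$ be the level $c$ part of $F|_Y$. We call $G$ \emph{$\zeta$-stable of level $c$} if it is supported on $Z^\zeta$, has $\zeta$-level $\le c$, and has $(-\zeta)$-level $\le-c$.

\begin{lem}\label{window}
\begin{enumerate}
\item Every complex $E$ on $Y$ of pure level $c$ equals $\overline{I(E)}$ for a stable complex $I(E)$. Near $Z_Y$, this is the pullback of $E$ to $Z_Y$. The rest of its support lies in cells with larger $\la\mu(\eta),\zeta\ra$.
\item If $F$ has level $\le c$ and $G$ is stable of level $c$, then $\RHom(F,G)=\RHom_Y(\bar F,\bar G)$. In particular $G\cong I(\bar G)$.
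\end{enumerate}
\end{lem}

\begin{proof}
The cells, ordered by $\la\mu(\eta),\zeta\ra$, form a Kirwan--Ness stratification of $Z^\zeta$. By genericity all components of $Y$ have the same position in this order. The local cohomology of $F^\vee\otimes G$ along $Z_{Y'}$ is filtered by the cohomology on $Y'$ of
\[
F^\vee\otimes G\otimes\Sym(N^+\oplus N^{-\vee})\otimes\det N^{-\vee}.
\]
So it has no invariants if, on $Y'$, the complex $F$ has $\zeta$-level $<c$ and $G$ has $(-\zeta)$-level $\le-c$.

By \cite[Theorem 2.10]{HL}, a complex has a unique extension across a stratum that satisfies both of these inequalities there. Extending the pullback of $E$ in this way defines $I(E)$. The vanishing above gives (2) for $G=I(E)$. For an arbitrary stable $G$ we get a map $G\to I(\bar G)$. Its cone $C$ is stable and has level $<c$, so $\RHom(C,C)=0$ by the same vanishing.
\end{proof}

\subsection{Tilting bundles}

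Choose a cocharacter $\xi$ in each chamber. A \emph{label} is a pair $y=(p,\chi)\in X^H\times\mathbb X^*(H)$. For a given chamber put
\[
\gamma_y=\chi-\mu_p(s)-\tfrac12\det N_p^+,\qquad c_y=\la\gamma_y,\xi\ra .
\]
Given bundles $\cT_y$, let $\cP$ be the category of finite sums of their degree shifts. Let $\cP_{\ge c}$ be its quotient by the maps that factor through sums of $\cT_z$ with $c_z<c$. Put
\[
\Delta_x(P)=\Hom_{\cP_{\ge c_x}}(P,\cT_x),\qquad V_x(P)=\Hom_{\cP_{\ge c_x}}(\cT_x,P).
\]
The following is proved in section 3.

\begin{thm}\label{tilt}
There is an equivariant tilting generator $\cT$ on $X$ with the following properties. For each chamber, the $H$-twists of its indecomposable summands can be indexed as $\cT_y$, $y=(p,\chi)$, so that:
\begin{itemize}
\item[(T1)] The weight $\chi$ occurs once in $\cT_y|_p$. All other weights of $\cT_y$ at fixed points have $\xi$-level $<c_y$.
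\item[(T2)] If $c_x=c_y$, then $\Delta_x(\cT_y)$ and $V_x(\cT_y)$ have dimension $\delta_{xy}$. There are finite minimal complexes $K_y=[\cdots\to\cT_y]$ and $K_y^\dagger=[\cT_y\to\cdots]$ over $\cP$, with $\cT_y$ in position $0$ and $c_z<c_y$ for all other summands $\cT_z$. For $P\in\cP$, the complex $\Hom(P,K_y)$ resolves $\Delta_y(P)$, and $\Hom(K_y^\dagger,P)$ resolves $V_y(P)$.
\item[(T3)] All terms of $K_y$ and $K_y^\dagger$ have $\zeta$-level $\le\la\gamma_y,\zeta\ra$ for every $\zeta$.
\end{itemize}
Properties (T1) and (T2) determine the $\cT_y$ up to degree shifts.
\end{thm}

By (T2),
\begin{equation}\label{orth}
V_x(K_y)\simeq\RHom(K_x^\dagger,K_y)\simeq\Delta_y(K_x^\dagger)\ \text{ is acyclic for }x\ne y .
\end{equation}
The $\xi$-weights of $\Gamma(\cT^\vee\otimes K_y)$ are bounded below, so $K_y$ is supported on $Z^\xi$. Likewise $K_y^\dagger$ is supported on $Z^{-\xi}$. By (T3) and Lemma~\ref{window}, the classes $[K_y]$ and $[K_y^\dagger]$ satisfy the axioms of \cite{Ok}. They are the stable bases for the two opposite chambers, up to signed monomials and the usual shift of $s$ by half the determinant of a polarization.

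Following \cite{H1,H2}, the \emph{bar map} $\beta$ is the map that inverts $v$ and sends $[K_y]$ to $[K_y^\dagger]$. The \emph{canonical basis} is a $\beta$-invariant basis $\{E_y\}$ of $K_{H\times\bS}(X)$ with $[K_y]-E_y\in\sum_zv\mathbb Z[v]E_z$.

In \cite{H1} the powers of $v$ in the definition of $\beta$ are fixed using a symplectic dual. We fix them so that $\beta$ is an involution. Two such choices differ by a diagonal matrix commuting with the matrix of $\beta$, so they give the same basis up to powers of $v$.

\begin{lem}\label{ringel}
Let $\xi',\xi''$ lie in adjacent chambers, and let $\zeta$ be generic in their common wall. Alternatively, let the chambers be opposite and $\zeta=0$. Let $y$ and $z$ be labels for $\xi'$ and $\xi''$ with the same fixed point $p$ and with $\gamma'_y=\gamma''_z$. Put $c=\la\gamma_y',\zeta\ra$ and $2m=\dim_pX^\zeta$.
\begin{enumerate}
\item For some $d'$ we have $I(\overline{K_y'^\dagger})\cong K''_z[-m]\la-d'\ra$. The summands attaining $\zeta$-level $c$ are the same in this complex as in $K_y'^\dagger$.
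\item If $\zeta=0$, then $K_y'$ and $K'^\dagger_y$ have length $n$. Their extreme terms opposite to $\cT'_y$ are $\cT''_z\la d\ra$ and $\cT''_z\la-d'\ra$, with $d+d'=2n$.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $K''_z$ is $\zeta$-stable. On $Y$ use the slope $s+\frac12\det N_Y^+$. By (T3), both $\overline{K'^\dagger_y}$ and $\overline{K''_z}$ are $\xi''$-stable on $Y$. By Lemma~\ref{window}, a $\xi''$-stable complex is a sum of extensions of structure sheaves of cells. Each of these contributes exactly one weight of extreme $\xi'$-level, namely the top term of its Koszul resolution. By (T1), the complex $K'^\dagger_y$ has only one such weight. This gives the isomorphism in (1).

The cone $C$ of $K'^\dagger_y\to I(\overline{K'^\dagger_y})$ has $\bar C=0$. Suppose that a minimal model of $C$ has a summand $\cT'_u$ attaining $\zeta$-level $c$, and take one with $c'_u$ maximal. By (T3) its distinguished weight has $\zeta$-level $c$. By (T1) and minimality this weight survives in $\bar C$, a contradiction. This proves (1).

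For (2), apply (1) to both chambers. The lowest weights of $K'_y|_p$ and $K'^\dagger_y|_p$ are $\chi\det N_p^-$ and $\chi(\det N_p^+)^{-1}$. Their degrees differ by $2n$.
\end{proof}

A complex over $\cP$ is \emph{linear} if its term in position $-j$ is a sum of objects $\cT_z\la j\ra$. We call $X$ \emph{positive} if, at every generic slope, the summands of $\cT$ can be shifted so that the radical of $\cP$ lies in positive degrees.

\begin{lem}\label{linear}
If $X$ is positive or $\dim X\le2$, the objects $\cT_y$ can be shifted so that all $K_y$ and $K_y^\dagger$ are linear. Then $\Ext^j(K_y,K_x)$ and $\Ext^j(K_x^\dagger,K_y^\dagger)$ lie in degrees $\ge-j$.
\end{lem}

\begin{proof}
Assume positivity. By Lemma~\ref{ringel}, the complex $K_y$ is a minimal resolution when read from either end. So its shifts in position $-j$ lie between $j$ and $d-n+j$. The analogous statement holds for $K_y^\dagger$. Since $d+d'=2n$, we get $d=d'=n$, and both complexes are linear.

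If $n=1$, both complexes have two terms. The map $\cT'_y\mapsto\cT''_z$ is injective and lowers the level, so we can arrange $d=1$ along each of its chains. The case $n=0$ is trivial.

By \eqref{orth} and induction, linearity forces $V_x(\cT_y)$ and $\Delta_x(\cT_y)$ into nonnegative degrees. The bounds then follow from (T2).
\end{proof}

\subsection{Hyperk\"ahler rotations}

Let $\cX\to\ft$ be the universal graded Poisson deformation of $X$. Its fiber $X_\eta$ is affine, and each $p\in X^H$ extends to a fixed section. Let $\mathbf h$ be the moment map of $\xi$, normalized to equal $\la\mu_p,\xi\ra$ on that section. Let $H_c\subset H$ be the compact torus.

\begin{dfn}
A hyperk\"ahler rotation of $X$ consists of a class $\eta$, an element $r\in\bS$ of order four, and maps $\rho$ and $\kappa$ as follows.
\begin{itemize}
\item[(R1)] $\rho$ is a graded antilinear automorphism of $\C[\cX]$ with $\rho^2=(-1)^{\deg}$. It fixes $\ft_{\mathbb R}^*$, and it reverses $H$-weights and the Poisson bracket.
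\item[(R2)] $\kappa:X\to X_\eta$ is an $H_c$-equivariant homeomorphism that respects the fixed sections, and $\rho(g)\circ\kappa=\overline{g\circ\kappa\circ r}$.
\item[(R3)] For each $\xi$, the function $f=\operatorname{Re}(\mathbf h\circ\kappa)$ decreases along the real flow that contracts each $Z_p$ to $p$. It tends to $-\infty$ on trajectories without a limit.
\end{itemize}
\end{dfn}

\begin{lem}\label{metric}
Suppose that $X$ has a complete hyperk\"ahler metric, invariant under the compact torus of $H\times\bS$, whose twistor family over $\C$ is $\cX|_{\C\eta}$. Suppose that the real structure is induced by an automorphism as in (R1). Then $X$ has a hyperk\"ahler rotation.
\end{lem}

\begin{proof}
The twistor lines give $\kappa$ and (R2). The function $f$ is the K\"ahler moment map, so the flow is its gradient flow. The twistor space is algebraic. By completeness, the twistor lines form a component of the semialgebraic set of real sections with normal bundle $\mathcal O(1)^{2n}$. Hence $f$ is semialgebraic. If $f$ is bounded on a trajectory, its derivative therefore decays exponentially. The trajectory then has finite length and converges.
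\end{proof}

The lemma applies to $T^*(G/P)$ with the metrics of \cite{Bi,Ko}. Here $\operatorname{Spec}\C[\cX]$ is the normalization of the image of $\cX$ in $\mathfrak g\times\ft$, and $\rho$ is induced by the Hermitian adjoint. The affine cone is hyperk\"ahler for every $X$ by \cite{XZ,Od}, and we expect that a rotation always exists for the canonical conical action.

\subsection{Main result}

For a root $\alpha$, the components of the fixed locus of $(\ker\alpha)^\circ$ are again conical symplectic resolutions \cite{Lo1}. We call them the \emph{rank one loci} of $X$. Let $h_{xy}(v)$ be the graded dimension of $V_x(\cT_y)$, and write $[K_y]=\sum_zg_{zy}(v)[\cT_z]$. By \eqref{orth}, the matrices $h$ and $g$ are inverse to each other.

\begin{thm}\label{main}
Suppose that $X$ has a hyperk\"ahler rotation, and that each rank one locus is positive or has dimension at most two. Then $X$ is positive. For every generic slope, the summands of $\cT$ can be graded so that the following hold in every chamber.
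\begin{enumerate}
\item The bar map is an involution, and the classes $[\cT_y]$ form the canonical basis.
\item The algebra $\Gamma(X,\cT^\vee\otimes\cT)$ is Koszul, and every $K_y$ is linear. For $x\ne y$, both $h_{xy}(v)$ and $g_{xy}(-v)$ lie in $v\mathbb Z_{\ge0}[v]$.
\item The Shapovalov forms satisfy the Hodge--Riemann relations of Theorem~\ref{HR}.
\item For the quantizations in large characteristic specified in section~\ref{verma}, the simple module labeled by $y$ has multiplicity $h_{xy}(1)$ in the Verma module labeled by $x$.
\end{enumerate}
\end{thm}

\begin{cor}
These conclusions hold if $X$ has a hyperk\"ahler rotation and the weights of each $N_p^+$ are pairwise linearly independent. In particular they hold for $T^*(G/P)$, for every semisimple $G$, every parabolic $P$ and every generic slope.
\end{cor}

\section{Construction of the tilting bundles}

\subsection{Quantization}

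Let $\cD$ be the canonical graded quantization of $\cX/\ft$, with $\deg\hbar=2$. Let $\cA$ be its algebra of $\bS$-finite global sections. We use the following facts, for which see \cite[\S3, \S5]{BPW} and \cite[\S2]{Lo2}.
\begin{itemize}
\item $\cD$ has an anti-automorphism that negates $\hbar$ and is the identity modulo $\hbar$.
\item A line bundle $\lambda$ quantizes to an invertible bimodule, which translates $\ft$ by $\hbar\lambda$.
\item $\cA$ depends only on the graded Poisson $\C[\ft]$-algebra $\C[\cX]$.
\end{itemize}
All these data are of finite type. We spread them out over a smooth finitely generated subring $\mathbf k\subset\C$ that is stable under conjugation. We then reduce along a map $\mathbf k\to\F=\bar\F_\ell$ with $\ell\gg0$.

\begin{lem}\label{cell}
The following hold over $\C$ and over $\F$.
\begin{enumerate}
\item There is an invariant open set $\mathbb A^{2n}\times\ft\subset\cX$ on which $\cD$ is the completed Weyl algebra. The space $\mathbb A^{2n}$ has no nonzero $H$-invariant vector field of degree $\le-2$.
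\item $H^1(X,T_X)^H$ vanishes in degrees $<-2$. The Kodaira--Spencer map identifies its degree $-2$ part with $\ft$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the cell decomposition for a generic cocharacter of $H\times\bS$ close to $\bS$. The coordinates of the open cell have positive weights, all smaller than the weight of the symplectic form. This excludes the vector fields in (1). The graded Darboux theorem and Poincar\'e lemma over $\C$ give the Weyl algebra.

The local cohomology of $\Omega^1$ along a cell has nonnegative weights, by the formula used in Lemma~\ref{window}. Weight zero occurs once for each cell of codimension one and for no other cell. Since the symplectic form identifies $T_X$ with $\Omega^1$, this gives (2).
\end{proof}

\subsection{Splitting bundles}

Let $\hat\cX$ be the completion of $\cX$ along the fiber over the vertex of $\operatorname{Spec}\F[\cX]$.

\begin{prop}\label{split}
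At $\hbar=1$, the quantization defines an Azumaya algebra on $\cX^{(1)}\times_{\ft^{(1)}}\ft$, where $\ft\to\ft^{(1)}$ is the Artin--Schreier map. For each $\lambda\in\mathrm{Pic}(X)$, it has an $H$-equivariant splitting bundle $\cE_\lambda$ on the copy of $\hat\cX^{(1)}$ over $\lambda$.

The character of $\cE_\lambda|_q$ is that of $\Sym N_q^+$ modulo $\ell$-th powers, translated so that its center is $-\ell\mu_q(s_\lambda)$ up to a bounded constant. Here $s_\lambda=s_0-\lambda/\ell$ for some $s_0\in\ft_{\mathbb Q}$.
\end{prop}

\begin{proof}
We first lift $\ell$-th powers to central sections. If a local section $z$ is central modulo $\hbar^k$, with $k\ge2$, then $\hbar^{-k}[z,-]$ defines a closed relative one-form. This form is exact on the open cell, because there we have the Weyl algebra. By Cartier's theorem the sheaf of closed forms modulo exact forms is torsion free, so the form is locally exact everywhere. We can therefore correct $z$ by a multiple of $\hbar^{k-1}$ and continue.

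Thus the center is a flat graded deformation of $X^{(1)}$ over $\ft\times\mathbb A^1$. By Lemma~\ref{cell}, it is the pullback of $\cX^{(1)}$ along a unique homogeneous map $\ft\times\mathbb A^1\to\ft^{(1)}$ of degree $\ell$, by a unique isomorphism. This map is Frobenius at $\hbar=0$. It is even in $\hbar$ and invariant under all translations by $\hbar\lambda$. Hence it is $\tau\mapsto\tau^\ell-\hbar^{\ell-1}\tau$ in integral coordinates.

The contracting action algebraizes $\cD$ to a locally free algebra of rank $\ell^{2n}$ over its center. Its fibers at $\hbar=0$ are Poisson simple with trivial Poisson center. So it is Azumaya where $\hbar\ne0$, as in \cite{BK}.

On the open cell of $X^{(1)}$, its Brauer class is that of the Weyl algebra, which is the class attached to the Liouville form \cite{BB}. Brauer classes on a smooth variety are determined on an open set, so the same holds on $X^{(1)}$. By \cite{KT}, the class attached to a one-form descends \'etale locally to the affinization when $H^1(\mathcal O)=H^2(\mathcal O)=0$. It therefore vanishes on the completion. The splitting extends along $\ft$ because $H^2(\mathcal O)=0$.

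Since $\cD$ has no higher cohomology, $\cE_0$ has no higher self-extensions. Rigidity makes $\cE_0$ equivariant for $H$, and extends its summands to $H\times\bS$-equivariant bundles on $\cX^{(1)}$; see \cite[\S5.2]{BM} and \cite{Ka}. We obtain $\cE_\lambda$ from $\cE_0$ by applying the bimodule of $\lambda$. This translates the weights at $q$ by $\mu_q(\lambda)$.

The algebra $\mathrm{End}(\cE_0|_q)$ has the character of the Frobenius neighborhood of $q$. By unique factorization, this determines the character of $\cE_0|_q$ up to translation. The center is read off from $\det\cE_0$.
\end{proof}

\subsection{Verma modules}\label{verma}

Let $\cA_\lambda$ be the fiber of $\cA_\F$ at $(\lambda,1)$. Write $\cA_{<0}$ and $\cA_{>0}$ for the parts of negative and positive $\xi$-weight.

\begin{lem}\label{generic}
Fix $N$. There is a hypersurface in $\ft$, independent of $\ell$, such that the following hold for all $\lambda$ outside its reduction and for all chambers.
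\begin{enumerate}
\item $\cA_\lambda/\cA_\lambda\cA_{<0}=\bigoplus_{q}\Delta(q)$. The simple quotients $L(q)$ of the $\Delta(q)$ are pairwise distinct, and $L(q)$ is the lowest constituent of $\cE_\lambda|_q$. Up to depth $N$, both $\Delta(q)$ and $L(q)$ have the character of $\Sym N_q^+$. The analogous statements hold for right modules $\Delta^r(q)$.
\item $\Delta^r(q)\otimes^L\Delta(q')$ is $\F$ if $q=q'$, and zero otherwise.
\item These modules have free resolutions whose first $2n+1$ terms are generated in weights bounded independently of $\ell$ and $\lambda$.
\item $\cE_\lambda$ generates the derived category.
\end{enumerate}
\end{lem}

\begin{proof}
Quantize a tilting generator given by \cite{Ka}. It generates the derived category of $\cD$-modules in either characteristic. By \cite[Theorem A]{BPW}, derived localization holds at the generic point of $\ft$. There the quantized generator is a summand of a finite complex of free modules. This statement spreads out and gives (4). It also bounds the homological degrees that matter in (2) by $2n$.

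At $\hbar=0$ and a generic point of $\ft$, the variety is smooth and affine. The modules in (1) become the coordinate rings of the cells for $\xi$ and $-\xi$. These cells are closed, and they meet transversally at the fixed points only. The weight spaces and $\mathrm{Tor}$ groups involved are finitely generated graded $\mathbf k[\ft,\hbar]$-modules.

By Nakayama's lemma, at the generic point the $\Delta(q)$ are therefore the Fock modules at the fixed points, and (2) holds. They are simple there, because $\cA$ is dense in the completed Weyl algebra at $q$. The action of weight zero elements on their lowest lines is computed in the formal neighborhood of $q$, and so is the action on the lowest line of $\cE_\lambda|_q$. Generic freeness now gives (1)--(3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tilt}]
Choose $\lambda$ as in Lemma~\ref{generic} with $s_\lambda$ very close to $s$. This is possible because a cube of side $\varepsilon\ell$ does not lie in a hypersurface of bounded degree.

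We identify equivariant bundles with their Frobenius twists, whose weights are multiplied by $\ell$. Then $\cE_\lambda=\bigoplus_q\cT(q)^\vee\otimes L(q)$, and we put $\cT=\bigoplus_q\cT(q)$. For $y=(q,\chi)$, let $L_y$ be the twist of $L(q)$ that is the lowest constituent of $\chi^\ell\otimes\cE_\lambda|_q$. Let $\cT_y$ be the corresponding twist of $\cT(q)$. The lowest weight of $L_y$ is $\ell\gamma_y+O(1)$, where $\gamma_y$ is computed at $s_\lambda$. We take $N$ large compared with this error.

Let $x=(q',\chi')$. The multiplicity of $\chi'$ in $\cT_y|_{q'}$ is that of $L_y$ in $\chi'^\ell\otimes\cE_\lambda|_{q'}$. For $y\ne x$ such a constituent lies at depth $>N$, so $c_y>c_x$. This is (T1).

Let $K_y$ be the minimal resolution of the Verma module over $L_y$. Let $K_y^\dagger$ be the dual of the minimal resolution of the right Verma module. Among the summands of $K_y$ in negative positions, take $\cT_z$ for which the lowest weight of $L_z$ is highest. By minimality and Lemma~\ref{generic}(2), the label $y$ occurs as a proper constituent of the right Verma module for $z$. So $c_z<c_y$. The same argument applies to $K_y^\dagger$, and (T2) follows.

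If $\cT_z$ occurs in $K_y$ or $K_y^\dagger$, then $L_z$ has a weight $\ell\gamma_y+O(1)$ by Lemma~\ref{generic}(3). Since $\cT_z^\vee\otimes L_z$ is a summand of $\cE_\lambda$, the weights of $\cT_z|_q$ lie within $O(1/\ell)$ of $\gamma_y+\mu_q(s_\lambda)+\Pi_q$. Each of the finitely many facet inequalities takes a discrete set of values at $s$. So the inequalities hold exactly at $s$, which is (T3).

These properties persist under flat deformation. The bundle $\cT$ lifts by rigidity, and $K_y$ lifts because $\Ext^2(K_y,K_y)=\Delta_y(K_y^{-2})=0$. The same holds for $K_y^\dagger$. By Nakayama's lemma the lifts resolve flat deformations of $\Delta_y$ and $V_y$. Lifting along an injective map $\mathbf k\to W(\F)$ gives the theorem over $\C$.

We prove uniqueness over any field. By (T1), the complexes of level $<c$ are those generated by the $\cT_z$ with $c_z<c$. So $K_y$ is the unique complex of level $\le c_y$, with top part $\chi$ at $p$, that is right orthogonal to all complexes of level $<c_y$. Similarly, $K_y^\dagger$ is the unique left orthogonal one.

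Now write a summand of a second such bundle as a minimal complex over $\cP$. Its last term survives under some $V_x$, and its first term under some $\Delta_x$. Both must therefore be in position $0$.
\end{proof}

\subsection{Duality}

Deform $\cT$ to $\cX$ and quantize it. Restrict to the parameters $t\eta+\hbar s$, and put $R=\C[t,\hbar]$. From now on $\cP$ denotes the resulting $R$-linear category. The modules $V_x(P)$ and $\Delta_x(P)$ are free over $R$.

Every equivariant module has the natural endomorphism $\omega=\hbar\,\xi-\mathbf h$, where $\mathbf h$ is now the quantum moment map that is even in $\hbar$. On the Fock module at $p$, Weyl ordering shows that $\mathbf h$ has lowest eigenvalue $\la\mu_p(t\eta+\hbar s)+\frac\hbar2\det N_p^+,\xi\ra$. Hence $\omega$ acts on $V_y$ and $\Delta_y$ by
\[
\omega_y=\hbar c_y-t\la\mu_p(\eta),\xi\ra .
\]

\begin{prop}\label{dual}
Assume (R1) and (R2). After suitable degree shifts, the $\cT_y$ carry nondegenerate Hermitian forms of degree zero with respect to $\rho$. The adjoint $a\mapsto a^*$ on $\cP$ is antilinear, preserves degrees, fixes $t$, $\hbar$ and $\omega$, and satisfies $a^{**}=(-1)^{\deg a}a$. In particular $K_y^\dagger=K_y^*$.
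\end{prop}

\begin{proof}
Since $\cA$ is canonical, $\rho$ lifts to an antilinear anti-automorphism of $\cA$ fixing $\hbar$. The lift is unique by Lemma~\ref{cell}(1), so its square is $(-1)^{\deg}$.

Let $\mathcal U$ be the locus where $\operatorname{Spec}\C[\cX]$ is smooth over $\ft$. Its complement has codimension at least three there, and at least two in $\cX$. For a bundle $F$ on $\mathcal U$, classical or quantized, let $F^*$ be its dual twisted by $\rho$.

Reduce along a map $\phi:\mathbf k\to\F$ and along its conjugate $\bar\phi$, and choose $\lambda$ suitable for both. We get an anti-isomorphism between the two reductions of $\cA$. It induces $\rho$ on the centers, again by Lemma~\ref{cell}(1). So if $\cE$ is a splitting bundle for $\phi$, then $\cE^*$ is one for $\bar\phi$ over $\mathcal U$.

Splitting bundles differ by line bundles, so $\cE^*$ extends to $\hat\cX^{(1)}$. It has the same characters as $\cE$ along the fixed sections. By the uniqueness in Theorem~\ref{tilt}, $\cT_y^*\cong\cT_y\la k\ra$ on $\mathcal U$ for some $k$. This holds in all reductions with $\ell\gg0$, hence over $\C$.

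The endomorphism algebra of a tilting bundle on a crepant resolution is Cohen--Macaulay. Thus $H^1(\mathcal U,\cT^\vee\otimes\cT)=0$, and the isomorphism quantizes.

Identify $F^{**}$ with $F$ through $-1\in\bS$. Transposition is then an antilinear operation on these isomorphisms, with square $(-1)^k$. Modulo the radical they span a line, so $k$ is even. We shift to make $k=0$, and then rescale and symmetrize.
\end{proof}

Consequently $\beta$ fixes every $[\cT_y]$, and $\Delta_x(\cT_y)$ has graded rank $h_{xy}$. For the rest of the paper, $X$ has a hyperk\"ahler rotation and we use this grading.

\section{Hodge--Riemann relations}

Fix a chamber and a square root $i$ of $-1$. The Shapovalov form on $V_x(P)$ is $\la b,b'\ra=b^*b'\in R$. It is Hermitian in even degrees and skew-Hermitian in odd degrees. The \emph{signature} of such a form on a complex vector space is $\sum\la b,b\ra$, summed over an orthogonal basis of even and odd vectors with $\la b,b\ra\in\{0,\pm1,\pm i\}$. Let $\sigma_{xy}$ be the signature of $V_x(\cT_y)$ at $(t,\hbar)=(0,1)$.

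\subsection{Self-dual factorizations}

Fix $y$ and put $W=\omega_y-\omega$. A \emph{factorization} is an object $Q=Q^0\oplus Q^1$ of $\cP$ with an odd endomorphism $D=(d_0,d_1)$ of degree one such that $D^2=W$. It is \emph{minimal} if $D$ lies in the radical. Every factorization is the sum of a minimal one and contractible ones of the form $(1,W)$.

Since $W$ kills $\Delta_y$, the higher homotopies of \cite{Ei} make $\bigoplus_jK_y^{-j}\la-j\ra$ a factorization. Here $D$ is the differential plus terms that increase $j$. Let
\[
Q=\bigoplus_z\cT_z\otimes(M_z^0\oplus M_z^1)
\]
be its minimal summand. It contains $\cT_y$ exactly once.

\begin{lem}\label{mf}
The decomposition of $Q$ can be chosen so that each $M_z^e$ has a nondegenerate form of degree zero, positive for $z=y$, and $d_1=-id_0^*$.
\end{lem}

\begin{proof}
The dual object $Q^*$ is a factorization with maps $(id_1^*,-id_0^*)$, and this operation is an involution. By (T2) and the finite filtration by $j$, the augmentation $\Hom(Q^*,Q)\to\Delta_y(Q^*)=R$ is a quasi-isomorphism. So there is a morphism $\varphi:Q^*\to Q$ that is the identity in $\cP_{\ge c_y}$. After averaging we have $\varphi^*=\varphi$.

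A minimal model of the cone of $\varphi$ involves only $\cT_z$ with $c_z<c_y$. Suppose it is nonzero, and apply $V_z$ with $c_z$ maximal. We get two matrices with entries in $(t,\hbar)$ whose product is the nonzero linear form $\omega_y-\omega_z$. This is impossible. Hence $\varphi$ is a homotopy equivalence of minimal objects, and so an isomorphism.

Modulo the radical, $\varphi$ is given by forms on the $M_z^e$. The remaining unipotent factor is removed by taking its square root.
\end{proof}

In particular, the degrees of $M_z^e$ are symmetric about zero, and $\sig M^e_z$ is an integer. Put $\nu_{zy}=\sig M_z^0+i\sig M_z^1$. For $c_x<c_y$, the map $d_0:V_x(Q^0)\to V_x(Q^1)$ is bijective at $(0,1)$ and multiplies the form by $i(c_y-c_x)$. Therefore
\begin{equation}\label{inverse}
\sigma\nu=1 .
\end{equation}

\subsection{Signatures}

\begin{prop}\label{signature}
The root $i$ and the signs of the forms on the $\cT_y$ can be chosen so that $\sigma=h(i)\,m$ for a real unitriangular matrix $m$.
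\end{prop}

\begin{proof}
Specialize to $(t,\hbar)=(1,0)$, and identify $X_\eta$ with $X$ by $\kappa$. A Hermitian bundle $F$ then has a perfect sesquilinear pairing between its fibers at $u$ and $ru$. An invariant positive metric converts this pairing into a lift of $r$ to $F$. The unitary part of the lift squares to the action of $-1\in\bS$.

Thus $F$ becomes a topological bundle $F^{\sig}$, equivariant for $\Gamma=H_c\times\la r\ra$. Its class does not depend on the metric. The trace of $r$ on a weight space at a fixed point is the signature of that space.

We use complexified $\Gamma$-equivariant $K$-theory, with characters of $\la r\ra$ evaluated at $r$. Then $v$ takes a value $\epsilon=\pm i$. The distinguished weight line in (T1) contributes the same unit to $\cT_y^{\sig}$ and to $\cT_y$, up to sign. We choose the sign of the form on $\cT_y$ so that the two agree. We claim that
\begin{equation}\label{claim}
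[Q^{0,\sig}]-i[Q^{1,\sig}]=[K_y],\qquad [Q^{0,\sig}]+i[Q^{1,\sig}]=[K_y^*].
\end{equation}

We have $\operatorname{Re}W=f-f(p)$ and $W\circ r=\bar W$. On $\{f<f(p)\}$, the map $(-W)^{-1/2}d_0$ is an isomorphism that multiplies the form by $-i$. So the left side of the first equation vanishes there.

Let $X_{<a}$ be the complement of the cells $Z_q$ with $f(q)\ge a$. By (R3), the set $X_{<f(p)}$ deforms equivariantly into $\{f<f(p)\}$. Hence the difference $\delta$ of the two sides vanishes on $X_{<f(p)}$.

By (T1), (T3) and our choice of signs, all weights of $\delta$ have $\xi$-level $<c_y$ and $(-\xi)$-level $\le-c_y$. Now add the cells one at a time, in order of increasing $f$. When $Z_q$ is added, the Gysin sequence shows that $\delta$ is a multiple of $[\mathcal O_{Z_q}]$. The $\xi$-weights at $q$ of a nonzero multiple span an interval of length at least $\la\det N_q^+,\xi\ra$. Those of $\delta$ lie in a half-open interval of that length. So $\delta=0$. The second equation follows in the same way, using $-\xi$.

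Regard the fixed point characters of the $\cT_y$ and the $\cT_y^{\sig}$ as the columns of triangular matrices $T$ and $T^{\sig}$. Put $m=T^{-1}T^{\sig}$. Then \eqref{claim} reads $m\bar\nu=g(\epsilon)$ and $m\nu=g(\bar\epsilon)$. Conjugating the first equation shows that $m$ is real. By \eqref{inverse}, $\sigma=h(\bar\epsilon)m$. Since $\sigma$ does not depend on $i$, we may take $i=\bar\epsilon$.
\end{proof}

\subsection{K\"ahler identities}

Consider the following weak Lefschetz bound on $X$:
\begin{equation}\tag{WL}
\Ext_X^j(K_y,K_x)\text{ lies in degrees }\ge-j\text{ for all }x,y,j .
\end{equation}
Set $t=0$. For a graded $\C[\hbar]$-module, let $F_k$ be the image at $\hbar=1$ of its degree $k$ part. Then $F_{k-2}\subset F_k$.

\begin{thm}\label{HR}
Assume (WL). Then every $K_y$ is linear. For $x\ne y$, the module $V_x(\cT_y)$ lies in positive degrees. Its form is nondegenerate on each $F_k$, and $i^{-k}\la\ ,\ \ra$ is positive definite on $F_k\cap F_{k-2}^\perp$.
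\end{thm}

\begin{proof}
Let $(\ ,\ )$ denote the given form on $Q^0$ and $-i$ times the given form on $Q^1$. Then $D$ is self-adjoint.

We use induction on $\gamma=c_y-c_x$, which takes a discrete set of values. Along with the statements for $V_x(\cT_y)$, we prove the following two assertions in $\cP_{\ge c_x}$.
\begin{itemize}
\item The complex $K_y$ is linear.
\item There is an orthogonal decomposition $Q=\bigoplus_{j\ge0}Q_j$, induced by decompositions of the $M_z$, with $Q_0=\cT_y$. The map $D$ changes $j$ by $\pm1$, and $i^{-j}(\ ,\ )$ is positive on the multiplicity spaces of $Q_j$.
\end{itemize}
Assume all this for smaller $\gamma$. We treat all labels $x$ of a given level $c$ together. Write
\[
\V=V_x(Q)=V\oplus U\oplus(M\otimes\C[\hbar]).
\]
Here $V=V_x(\cT_y)$ and $M=M_x^0\oplus M_x^1$, while $U=\bigoplus_{j\ge1}U^j$ comes from the labels strictly between $x$ and $y$. By induction $U$ lies in positive degrees. At $\hbar=1$ it is an orthogonal sum of pieces $U^{j,k}$, with $k\geq1$, on which $i^{-j-k}(\ ,\ )$ is positive. On $\V$ we have $D^2=\gamma\hbar$.

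\emph{Step 1: $M$ lies in degree zero.} Suppose that $\cT_x\la d\ra$ occurs in $K_y^{-j}$ with $d>j$. The projection to this summand is an element of $\Delta_x(K_y)/\hbar$, in position $j$ and degree $-d$. By minimality it is not a coboundary.

Its coboundary vanishes on the summands $\cT_x$, again by minimality. It vanishes on the summands $\cT_z\la j+1\ra$ with $c<c_z<c_y$, because $\Delta_x(\cT_z)$ is zero in degree $j+1-d\le0$. So it is a nonzero class, which contradicts (WL). Thus $M$ lies in degrees $\le0$. By Lemma~\ref{mf} it lies in degree zero.

\emph{Step 2: $V$ lies in positive degrees.} Let $b\in V$ have degree $k\le0$. An endomorphism of $\cT_x$ that factors through $\cT_y$ is divisible by $\hbar$. The components of $D$ from $\cT_y$ to $Q_j$ with $j>1$ factor through level $c$. Hence the components of $Db$ in $M$ and in $U^j$ with $j>1$ are divisible by $\hbar$, and they vanish for degree reasons.

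So $Db$ lies in the degree one part of $U^1$, where the form is definite. Also $(b,b)=0$, since it is divisible by $\hbar$ and has degree $2k$. Then $(Db,Db)=\gamma\hbar(b,b)=0$. Thus $Db=0$, and so $b=0$.

The exactness \eqref{orth} and minimality now show that $\cT_x\la d\ra$ occurs in $K_y^{-j}$ only for $d\ge j$. Together with Step 1, this makes $K_y$ linear in $\cP_{\ge c}$. Its factorization therefore has no contractible summand there and equals $Q$. By \eqref{orth} again,
\begin{equation}\label{onto}
\text{the $V$-component of }D:\V\to\V\text{ is surjective.}
\end{equation}

\emph{Step 3: the form on $V$ is nondegenerate on each $F_k$.} From now on $\hbar=1$. Let $b\in V$ lie in $F_k\cap F_k^\perp$, with $k\ge1$. Then $Db\in U^1\oplus M$ lies in $F_{k+1}\cap F_{k-1}^\perp$, so it belongs to $U^{1,k+1}$. Since $(Db,Db)=\gamma(b,b)=0$, we get $Db=0$ and $b=0$.

We obtain an orthogonal decomposition
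\[
\V=M\oplus\bigoplus_{j\ge0,\ k\ge1}\V^{j,k},
\]
where $\V^{0,k}=V\cap F_k\cap F_{k-2}^\perp$ and $\V^{j,k}=U^{j,k}$ for $j\ge1$. We assign $k=0$ to $M$. Since $D$ is self-adjoint, it is a sum $D_++D_-$ of terms that change $k$ by $\pm1$.

On $\V^{j,k}$ put $[\ ,\ ]=i^{-j-k}(\ ,\ )$. This Hermitian form is nondegenerate, and it is positive for $j\ge1$. Let $a$ and $e$ be the components of $D$ of bidegrees $(1,-1)$ and $(1,1)$. Let $a^\star$ and $e^\star$ be their adjoints for $[\ ,\ ]$. Then $D_+=a^\star+e$ for $k\ge1$, and $D_-=a-e^\star$ for $k\ge2$. The equation $D^2=\gamma$ gives
\begin{align*}
&(a^\star)^2=e^2=a^\star e+ea^\star=0&&(k\ge1),\\
&ae+ea=0,\qquad L:=aa^\star+a^\star a=\gamma+ee^\star+e^\star e&&(k\ge2),\\
&ae^\star+e^\star a=0&&(k\ge3).
\end{align*}

\emph{Step 4: positivity on $V$.} Let $k\ge2$. By \eqref{onto}, the map $a^\star$ is onto $\V^{0,k}$, so $a$ is injective on $\V^{0,k}$. Hence $\{b,b'\}=[ab,ab']=[b,Lb']$ is a positive definite form on this space. The identities give $ae^\star eb=e^\star eab$, so
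\[
\{b,e^\star eb\}=[eab,eab]\ge0 .
\]
Thus $L=\gamma+e^\star e$ is a positive operator for $\{\ ,\ \}$. It follows that $[b,b]=\{b,L^{-1}b\}>0$ for $b\ne0$.

Only $\V^{0,1}$ remains. If $[\ ,\ ]$ has $n_-$ negative directions there, then $\sigma_{xy}-h_{xy}(i)=-2in_-$. By induction $\sigma=h(i)$ for all shorter pairs, so the corresponding off-diagonal entries of $m$ vanish. Proposition~\ref{signature} then shows that $\sigma_{xy}-h_{xy}(i)=m_{xy}$, which is real. Hence $n_-=0$.

\emph{Step 5: the decomposition of $M$.} The map $D$ identifies $M$ with the kernel of $D_+$ on $\bigoplus_j\V^{j,1}$, and it multiplies the form by $\gamma$. For $z\in\V^{j-1,1}$ with $a^\star z=0$, put $w=L^{-1}ez$. Since $L$ commutes with $a^\star$ and $e$, both of them kill $w$. Therefore $a^\star aw=ez$ and $eaw=0$, so $D_+(z-aw)=0$.

Let $M_j$ be the space of these elements $z-aw$. It lies in $\V^{j-1,1}\oplus\V^{j+1,1}$. The lowest component of any element of $\ker D_+$ is killed by $a^\star$, so $M=\bigoplus_{j\ge1}M_j$. The sum is orthogonal, because the image of $a$ is orthogonal to the kernel of $a^\star$.

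Write $\|\cdot\|$ for the norm of $[\ ,\ ]$. Then
\[
\|aw\|^2=\gamma\|w\|^2+\|e^\star w\|^2=[e^\star w,z].
\]
By the Cauchy--Schwarz inequality, $\|aw\|<\|z\|$ for $z\ne0$. Hence
\[
i^{-j}(z-aw,z-aw)=\|z\|^2-\|aw\|^2>0 .
\]

By construction, $D$ connects $\cT_x\otimes M_j$ only with $Q_{j\pm1}$. By Step 2, a map between higher labels that factors through level $c$ has degree at least two. So $D$ acquires no other new components, and the induction is complete.
\end{proof}

\section{Reduction to rank one}

\subsection{The weak Lefschetz bound}

We return to complexes on $X$. Let $\xi',\xi'',\zeta$ be as in Lemma~\ref{ringel}. We call $[k]\la k\ra$ a \emph{linear shift}.

\begin{lem}\label{shift}
The complex $I(\overline{K_y'^*})$ is a linear shift of $K''_z$.
\end{lem}

\begin{proof}
By Lemma~\ref{ringel}(1), the summand $\cT''_z$ occurs exactly once in $K'_y$, in position $-m$ and with shift $d'$. So it survives in the minimal factorization $Q$. Its multiplicity space there is a line of degree $d'-m$. Lemma~\ref{mf} forces $d'=m$.
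\end{proof}

\begin{lem}\label{rankone}
Assume the hypothesis of Theorem~\ref{main}. Let $\zeta$ be generic in a wall of the chamber of $\xi'$, and suppose that $\la\gamma'_x,\zeta\ra=\la\gamma'_y,\zeta\ra$. Then $\Ext^j(K'_y,K'_x)$ lies in degrees $\ge-j$.
\end{lem}

\begin{proof}
By Lemma~\ref{window}, this group equals $\Ext^j(\overline{K'_y},\overline{K'_x})$. We may therefore assume that both complexes live on the same rank one locus $Y$.

The same lemma shows that $\Delta'_x$ kills the summands of lower $\zeta$-level. By duality so does $V'_x$. Hence $K'^*_x$ is left orthogonal to the cone of $K'^*_y\to I(\overline{K'^*_y})$, and
\[
\Ext^j(K'^*_x,K'^*_y)=\Ext_Y^j(\overline{K'^*_x},\overline{K'^*_y}).
\]

The complexes $\overline{K'_y}$ and $\overline{K'^*_y}$ are stable on $Y$ for the slope $s+\frac12\det N_Y^+$. They remain so after a small generic perturbation of that slope. They also have the same top weight line. So they equal $K^Y_y\la e_y\ra$ and $K_y^{Y\dagger}\la e_y\ra$ for a single integer $e_y$, where $K^Y$ and $K^{Y\dagger}$ are the linear complexes that Lemma~\ref{linear} provides on $Y$.

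Thus $\Ext^j(K'_y,K'_x)$ lies in degrees $\ge-j+e_x-e_y$, and $\Ext^j(K'^*_x,K'^*_y)$ lies in degrees $\ge-j-e_x+e_y$. By Proposition~\ref{dual} these two groups have the same graded dimension. Both bounds therefore apply to the first group.
\end{proof}

\begin{prop}\label{WL}
Under the hypothesis of Theorem~\ref{main}, the bound (WL) holds in every chamber.
\end{prop}

\begin{proof}
Fix $\xi$. Let $\mathcal N$ be the class of complexes $F$ such that $\Ext^j(F,K_x)$ lies in degrees $\ge-j$ for all $x$ and $j$. It is closed under extensions and linear shifts. It is also closed under tensoring with $C^\vee$, where $C$ is a complex of graded vector spaces with $H^j(C)$ in degrees $\ge-j$.

By \eqref{orth}, every $K^*_y$ lies in $\mathcal N$. By Lemma~\ref{shift} with $\zeta=0$, so do the complexes $K_z$ of the opposite chamber.

Take a gallery from the opposite chamber to that of $\xi$ which crosses each root hyperplane once. Consider a step from $\xi''$ to $\xi'$ across $\alpha^\perp$. Then $\la\alpha,\xi'\ra$ and $\la\alpha,\xi\ra$ have the same sign. Assume that all $K''_z$ lie in $\mathcal N$. We show that $K'_y\in\mathcal N$ for each $y=(p,\chi)$. Put $c=\la\gamma_y',\zeta\ra$.

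If $F$ has $\xi'$-level $\le b$, then by (T2) the cone of
\[
\bigoplus_{c'_x=b}K'^*_x\otimes\RHom(K'^*_x,F)\to F
\]
has $\xi'$-level $<b$. We iterate this, starting from $K_y'$, and identify the multiplicities by \eqref{orth}. For every $N$ we obtain $K'_y$ as an iterated extension of the objects
\[
K'^*_x\otimes\RHom(K'_y,K'_x)^\vee\qquad(c'_x\ge-N)
\]
and of a remainder built from summands $\cT'_u$ with $c'_u<-N$. By Lemma~\ref{window}, only labels with $\la\gamma'_x,\zeta\ra\le c$ occur. So all terms have $\zeta$-level $\le c$.

Apply the exact functor $F\mapsto I(\bar F)$. In $\bar F$ we keep only the component of $X^\zeta$ through $p$, and on it only the $(\ker\alpha)^\circ$-weight of $\chi$. This functor fixes $K_y'$ and kills the pieces with $\la\gamma'_x,\zeta\ra<c$. By Lemmas~\ref{shift} and~\ref{rankone}, it sends the other pieces into $\mathcal N$.

By (T3), a summand $\cT'_u$ of the remainder contributes only if $\gamma'_u\in\gamma'_y+\mathbb R\alpha$. For such $u$ we have $\la\gamma'_u,\xi\ra\to-\infty$ as $N\to\infty$. There are finitely many $\cT'_u$ up to twist, so the $\xi$-level of the image of the remainder also tends to $-\infty$. For a fixed $K_x$, this image has no $\Ext$ to $K_x$ once $N$ is large. Hence $K_y'\in\mathcal N$.

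At the end of the gallery we obtain (WL).
\end{proof}

\subsection{Proof of the main theorem}

By Proposition~\ref{WL}, Theorem~\ref{HR} applies. It gives (3), the linearity of $K_y$, and the statements about $h$ and $g$. The classes $[\cT_y]$ are $\beta$-invariant by Proposition~\ref{dual}. Since $g_{zy}\in v\mathbb Z[v]$ for $z\ne y$, they form the canonical basis. This is (1).

The kernel of $\cP_{\ge c}\to\cP_{>c}$ is spanned by composites of elements of $\Delta_x$ and $V_x$ with $c_x=c$. In a fixed degree, the maps between two given objects that factor through sufficiently low levels vanish. This is because $A=\Gamma(X,\cT^\vee\otimes\cT)$ is bounded below and has finite dimensional graded pieces. So $A$ is nonnegatively graded with $A_0$ semisimple, and $X$ is positive.

Koszulity follows by Kaledin's argument \cite[\S5.5]{BM}. For simple modules, positivity places $\Ext_A^j$ in degrees $\le-j$. The volume form has degree $2n$, so Serre duality with $\Ext^{2n-j}_A$ places it in degrees $\ge-j$. This proves (2).

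Finally, in the notation of section~\ref{verma}, the multiplicity of $L_y$ in the Verma module over $L_x$ is the dimension of $\Delta_x(\cT_y)$, which is $h_{xy}(1)$. This is (4). \qed

\subsection{The remaining case}

Section 4 makes no assumption on the rank one loci. For any $X$ with a hyperk\"ahler rotation, it shows together with Lemma~\ref{linear} that positivity of the self-dual grading is equivalent to (WL). What is missing for the full conjecture on these varieties is therefore the bound (WL) when $H$ has rank one and $\dim X\ge4$. We do not know a general proof of it.

\end{document}
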